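\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remarks}[subsubsection]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\N}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}

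\begin{document}

\title[Prime geodesics on Shimura curves]{The prime geodesic theorem for Shimura curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Selberg trace formula counts the closed geodesics of norm at most $x$ on a compact hyperbolic surface with an error $O(x^{3/4})$. Smaller exponents have been obtained for congruence groups defined over $\Q$, by comparison with modular curves.

We obtain the error $O(x^{9/13+\eps})$ for every cocompact congruence Fuchsian group, over every totally real field. This covers the Klein quartic and the Bolza surface, and it also improves the known exponent for compact surfaces over $\Q$. We prove an asymptotic formula in intervals of length $x^{1/2+\eps}$ as well. The main tool is a Kuznetsov formula in which representations are weighted by their characters at the Archimedean and ramified places.
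\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Closed geodesics}

The purpose of this article is to lower the exponent $\frac34$ in the prime geodesic theorem for all compact congruence quotients of the hyperbolic plane $\HH$, whatever the totally real field $F$ from which they arise.

For a lattice $\Gamma\subset\PSL_2(\RR)$, put
$$\Psi_\Gamma(x)=\sum_{NP\le x}\log NP_0,$$
where $P$ runs over the hyperbolic conjugacy classes, $P_0$ is the primitive class underlying $P$, and $\log NP$ is the length of the corresponding geodesic. The Selberg trace formula gives
\begin{equation}\label{classical}
\Psi_\Gamma(x)=x+\sum_{\frac12<s_j<1}\frac{x^{s_j}}{s_j}+O(x^{3/4}),
\end{equation}
where the $s_j(1-s_j)$ are the small Laplace eigenvalues \cite{Hejhal,Randol}.

For the modular group, Iwaniec \cite{Iwaniec} used the Kuznetsov formula to reach the exponent $\frac{35}{48}$ (we omit $\eps$ in this discussion). It was lowered to $\frac7{10}$ by Luo and Sarnak \cite{LS}, to $\frac{71}{102}$ by Cai \cite{Cai}, to $\frac{25}{36}$ by Soundararajan and Young \cite{SY}, to $0.69359\ldots$ by Acosta Reche \cite{AR2}, and to $\frac9{13}=0.69230\ldots$ by Kaneko \cite{Kaneko}. Koyama \cite{Koyama} was the first to treat compact surfaces, obtaining $\frac7{10}$ for unit groups of quaternion algebras over $\Q$. Tang, Wu, Yang and Yang \cite{TWYY} extended this to principal congruence subgroups. Acosta Reche \cite{AR1,AR2} obtained his exponent for all congruence subgroups of the norm one groups of these algebras.

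The results on compact surfaces are all proved by reduction to subgroups of the modular group. This is not possible when $F\ne\Q$, because the Jacquet--Langlands correspondence then leads to Hilbert modular forms of mixed weight $(0,2,\dots,2)$. I am not aware of any power saving over \eqref{classical} in that case. We prove the following; congruence groups are defined in \S\ref{ssnotation}.

\begin{maintheorem}
For every cocompact congruence Fuchsian group $\Gamma$ and every $\eps>0$,
$$\Psi_\Gamma(x)=x+O_{\Gamma,\eps}(x^{9/13+\eps}).$$
Moreover, $\Psi_\Gamma(x+y)-\Psi_\Gamma(x)\sim y$ as $x\to\infty$, uniformly for $x^{1/2+\eps}\le y\le x$.
\end{maintheorem}

\subsection{Overview}

We sort geodesics by their traces $t\in F$. Up to a negligible error, the multiplicity of $t$ is given by a quadratic $L$-value times a product of local densities. The traces do not fill an arithmetic progression, as they do over $\Q$; they are the points of a lattice which lie in a tube. We cut the count into smooth sums over about $H$ consecutive traces of size $Z\le x^{1/2}$, normalized to have main term of size $H$. Each sum is evaluated in two ways, with errors
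\begin{equation}\label{twobounds}
Z^\eps\big(H^{5/6}+Z^{1/3}\big)\qquad\text{and}\qquad Z^{1/2+\eps}H^{-1/4}.
\end{equation}
The smaller of the two is always $O(Z^{5/13+\eps})$.

This division of the problem is that of \cite{SY}. The first estimate follows Bykovski\u\i\ \cite{Bykovskii} and \cite{SY} in applying Poisson summation to a truncated $L$-series, and follows Kaneko \cite{Kaneko} in bounding the remainder by a sixth moment. The second is the analog of the Luo--Sarnak bound. As in \cite{Iwaniec,LS}, it comes from removing the harmonic weights in the Kuznetsov formula.

To carry this out for arbitrary $F$ and $\Gamma$, one needs a Kuznetsov formula which counts representations with the multiplicities that they have in the trace formula. We get one by integrating the usual formula over a torus at all Archimedean and ramified places. The Bessel transforms and ramified Kloosterman sums are then replaced by the Fourier transforms of the local densities. That a Fourier transform in the trace variable links the two formulas goes back to Rudnick \cite{Rudnick}, and was established over every local field by Sakellaridis \cite{Sak}; we prove the version that we need directly. Both estimates \eqref{twobounds} then rest on one local fact: these Fourier transforms decay like $|\xi|^{-3/2}$, and so are integrable. No explicit calculation at the ramified places is required.

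\subsection{Index of main results}

\begin{itemize}
\item Theorem \ref{thmKuz} is the Kuznetsov formula with character weights.
\item Theorem \ref{thmspectral} is the Luo--Sarnak bound over $F$.
\item Propositions \ref{propshort} and \ref{proplong} are the two estimates \eqref{twobounds}.
\item Theorem \ref{thmmain} contains the Main Theorem. It also gives the exponent that follows from a zero-free half-plane for quadratic $L$-functions.
\end{itemize}

\subsection{Example: the Klein quartic}

Let $F=\Q(\cos\frac{2\pi}7)$, and take the quaternion algebra ramified at two real places and nowhere else. The norm one units of a maximal order give the $(2,3,7)$ triangle group, and the principal congruence subgroup at the prime above $7$ uniformizes the Klein quartic \cite{Elkies}. Hyperbolic traces are integers of $F$ with two conjugates in $(-2,2)$. At each of these two places the local density is a multiple of $\sqrt{4-t^2}$. Its Fourier transform is $J_1(4\pi\xi)/\xi$, in which one recognizes the Bessel function of the Petersson formula in weight two. The Bolza surface, with $F=\Q(\sqrt2)$, is another congruence example \cite{KKSV}.

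\subsection{Open problems}

\begin{enumerate}
\item Our implied constants depend on $\Gamma$. A polynomial dependence on the volume would require a uniform version of Lemma \ref{lemdecay}, among other things.
\item The Riemann hypothesis for quadratic $L$-functions gives only the exponent $\frac23$ by this method, while $\frac12$ is expected.
\item The method says nothing about arithmetic groups which are not congruence.
\end{enumerate}

\subsection{Notation}\label{ssnotation}

We fix a totally real field $F$ with adele ring $\A$, and a real place $v_0$. We also fix a quaternion division algebra $B$ over $F$, ramified at all other real places, with an isomorphism $B_{v_0}\simeq M_2(\RR)$. Its reduced trace and norm are $\tr$ and $\nr$. We write $B^\nu$ for the variety $\{\nr=\nu\}$, $G$ for the quotient of $B^\times$ by its center, and $[G]=G(F)\backslash G(\A)$; similarly for $[B^1]$.

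For a compact open subgroup $U\subset B^1(\A_f)$, let $\Gamma_U=B^1(F)\cap U$. A \emph{cocompact congruence Fuchsian group} is a lattice in $\PSL_2(\RR)$ which contains the image of $\Gamma_U$, for some $F$, $B$ and $U$. Such a lattice lies in the commensurator of $\Gamma_U$, which is $G(F)$ \cite[\S8.4]{MR}.

Let $S$ be a finite set of places containing those which are Archimedean, lie over $2$, or ramify in $F/\Q$ or in $B$. We take it so large that the ring $R$ of $S$-integers is principal, and put $S'=S\smallsetminus\{v_0\}$. For $v\notin S$ we identify the completion $\mathcal O_v$ of a fixed maximal order of $B$ with $M_2(\mathfrak o_v)$. A superscript $S$ on an $L$-function means that the factors at $S$ are omitted.

Let $\psi$ be the standard character of $F\backslash\A$. Additive measures are self-dual, and $d^\times x=dx/|x|$. Then $R$ is a self-dual lattice in $F_S=\prod_{v\in S}F_v$. For $0\ne n\in R$ we put $\N n=\#R/nR=|n|_S$. A sum over $(n)$ runs over the non-zero ideals of $R$. The Kloosterman sums satisfy Weil's bound (see \cite{BM} for number fields):
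\begin{equation}\label{Weil}
\Kl(a,b;q):=\sum_{xy\equiv1\ (q)}\psi_S\Big(\frac{ax+by}q\Big)\ll \N(\gcd(a,q))^{1/2}\,\N q^{1/2+\eps}.
\end{equation}

The number $\eps\in(0,\frac14)$ is arbitrarily small, and may change from line to line. Implied constants may depend on $\eps$, on $B$ and $S$, and on all data described as fixed.

\section{Basic tools: trace densities, spherical test functions, lattice sums}

\subsection{Trace densities}

Let $D$ be a quaternion algebra over a completion $F_v$, and let $\nu\in F_v^\times$. Dividing additive Haar measure by the differential of the norm, we get a measure $dg$ on $D^\nu$. For $D=M_2(F_v)$ it is
$$dg=dx\,dz\,d^\times c,\qquad g=\begin{pmatrix}x&(xz-\nu)/c\\c&z\end{pmatrix}.$$
For $\varphi\in C_c^\infty(D^\nu)$, let $\varphi^\flat(t)\,dt$ be the push-forward of $\varphi\,dg$ under the trace. Its Fourier transform is
$$\varphi^\sharp(\xi)=\int_{D^\nu}\varphi(g)\psi(\xi\tr g)\,dg.$$
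We use the same notation for finite products of places. For $D=M_2(F_v)$ we have $\varphi^\sharp(\xi)=\int J_\varphi(c,\xi)\,d^\times c$, where
$$J_\varphi(c,\xi)=\iint\varphi\begin{pmatrix}x&(xz-\nu)/c\\c&z\end{pmatrix}\psi(\xi(x+z))\,dx\,dz.$$

\begin{lemma}\label{lemdecay}
For fixed $\varphi$ we have $\varphi^\sharp(\xi)\ll(1+|\xi|)^{-3/2}$. In particular, $\varphi^\flat$ is continuous. If $D=M_2(F_v)$, then also
$$\int|J_\varphi(c,\xi)|\,d^\times c\ll(1+|\xi|)^{-3/2}.$$
\end{lemma}

\begin{proof}
We use the stationary phase bound, valid over $\RR$ and over $p$-adic fields: an oscillatory integral in $n$ variables whose phase has only non-degenerate critical points is $O((1+|\xi|)^{-n/2})$.

Write $g=t/2+g'$ with $\tr g'=0$, so that $t^2/4+\nr g'=\nu$. The trace is submersive where $g'\ne0$. Near a point with $g'=0$, we can use $g'$ as a coordinate, and the Hessian of $t$ is a non-zero multiple of the ternary form $\nr$. This proves the first bound.

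For the second, we may assume that $\varphi$ is supported in $\{c\ne0\}$ or in $\{x\ne0\}$. In the first case, $(x,z,c)$ are coordinates, and $J_\varphi$ decays rapidly in $\xi$, with $c$ in a compact subset of $F_v^\times$. In the second case, write the upper right entry as $xb$. Then $(x,b,c)$ are coordinates, $z=\nu/x+bc$, and
$$|c|^{-1}J_\varphi(c,\xi)=\int\Big(\int\varphi(x,b,c)\psi(\xi cb)\,db\Big)\psi\big(\xi(x+\nu/x)\big)\,dx.$$
The inner integral is a test function of $x\in F_v^\times$ which decays rapidly in $\xi c$. The critical points of $x+\nu/x$ are non-degenerate. Hence the right hand side is $O((1+|\xi|)^{-1/2}(1+|\xi c|)^{-2})$. We integrate this against $dc$ over a compact set.
\end{proof}

\subsection{Spherical test functions}

For $k\in C_c^\infty([0,\infty))$ and $g\in\GL_2(\RR)$, put $\varphi_k(g)=k(\|g\|^2/\det g-2)$ if $\det g>0$, and $\varphi_k(g)=0$ otherwise. Here $\|g\|^2$ is the sum of the squares of the entries. This function corresponds to the point-pair invariant $k(z,z')=k(|z-z'|^2/\Im z\,\Im z')$. The latter acts on eigenfunctions of eigenvalue $\frac14+r^2$ by the Selberg transform
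$$h(r)=\int_\RR Q(e^u+e^{-u}-2)e^{iru}\,du,\qquad Q(w)=\int_\RR k(w+y^2)\,dy.$$

The symbols $\varphi_k^\flat$, $\varphi_k^\sharp$ will refer to the restriction to $\SL_2(\RR)$; other positive determinants differ by a rescaling. Let $t$ be the trace of $g\in\SL_2(\RR)$, and $y$ the difference of its off-diagonal entries. Then $\|g\|^2+2=t^2+y^2$, and $dg$ pushes forward to $\pi\,dt\,dy$ on $\{t^2+y^2\ge4\}$. Therefore
\begin{equation}\label{flatk}
\varphi_k^\flat(t)=\pi\int_{t^2+y^2\ge4}k(t^2+y^2-4)\,dy,
\end{equation}
which equals $\pi Q(t^2-4)$ for $|t|\ge2$. We set
$$\|k\|_\eps=\sup_\xi|\xi|^{1/2-\eps}|\varphi_k^\sharp(\xi)|.$$

Let $Z\ge4$ and $1\le H\le Z$. A \emph{$(Z,H)$-window} is a smooth function $W$, supported in a subinterval of $[Z,2Z]$ of length at most $H$, such that $W^{(j)}\ll_jH^{-j}$ for all $j\ge0$. The implied constants here are regarded as fixed.

\begin{lemma}\label{lemtest}
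\begin{enumerate}
\item Let $W$ be a $(Z,H)$-window, and $T=Z/H$. There is a function $k=k_W$ with $k(0)\ll1$ and $\|k\|_\eps\ll H^{1/2+\eps}$, such that $\varphi_k^\flat(t)$ equals $\pi W(|t|)$ for $|t|\ge2$ and is $O(1)$ for $|t|<2$. Its transform satisfies $h(i/2)=2\int W+O(1)$, and
$$h(r)\ll T^{-1}(1+|r|/T)^{-4}\quad(r\in\RR),\qquad h(ir)\ll T^{-1}Z^{2r}\quad(0\le r\le\tfrac12).$$
\item Let $T\ge1$. There is a function $k$ with $k(0)\ll T^2$ and $\|k\|_\eps\ll1$, whose transform is non-negative on $\RR\cup i[-\frac12,\frac12]$, and at least $\frac14$ on the part of this set where $|r|\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define $Q\in C_c^\infty(\RR)$ by $Q(t^2-4)=W(t)$ for $t\ge2$, and $Q(w)=0$ for $w\le0$. For all real $u$, put
$$k(u)=-\frac1\pi\int_u^\infty Q'(w)(w-u)^{-1/2}\,dw.$$
By Abel inversion, $\int k(w+y^2)\,dy=Q(w)$ for all real $w$. For $u\le0$, integration by parts gives $k(u)\ll\int_{12}^\infty w^{-3/2}dw\ll1$. By \eqref{flatk},
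$$\varphi_k^\flat(t)=\pi W(|t|)-\pi\int_{t^2+y^2<4}k(t^2+y^2-4)\,dy.$$
The Fourier transform of the first term is $O(H(1+H|\xi|)^{-2})$. That of the second is a constant times
$$\int_0^2k(\rho^2-4)J_0(2\pi\xi\rho)\rho\,d\rho\ll(1+|\xi|)^{-1/2}.$$
This bounds $\|k\|_\eps$.

The function $h$ is the Fourier transform of $u\mapsto W(2\cosh\frac u2)$. The latter is supported in two intervals of length $O(1/T)$, on which $e^{|u|}\asymp Z^2$, and its $j$-th derivative is $O(T^j)$. This gives the bounds for $h$. Finally, $h(i/2)=2\int W(t)\,t(t^2-4)^{-1/2}dt$.

(2) Take a smooth, non-negative, radial function on $\HH$ of mass one, bounded by $O(T^2)$ and supported in the ball of radius $1/(10T)$ about $i$. Its transform is real on the given set. It is an average of $(\Im z)^{1/2+ir}$ over the ball, and so is at least $\frac12$ for $|r|\le T$. Let $k$ be the convolution square of this function. Then $k(0)\ll T^2$, $k\ge0$ and $\int k\ll1$. By \eqref{flatk},
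$$\varphi_k^\sharp(\xi)=2\pi^2\int_2^\infty k(\rho^2-4)J_0(2\pi\xi\rho)\rho\,d\rho\ll(1+|\xi|)^{-1/2}.$$
This bounds $\|k\|_\eps$.
\end{proof}

\subsection{Lattice sums}

For $\xi\in F$, put $\Delta(\xi)=\prod_{v\in S'}(1+|\xi|_v)^{-3/2}$.

\begin{lemma}\label{lemlattice}
\begin{enumerate}
\item Let $0\ne q\in R$, and let $Y_v>0$ for $v\in S'$. Two distinct elements of $q^{-1}R$ which satisfy $|\xi|_v\le Y_v$ for all $v\in S'$ are at distance $\gg(\N q\prod Y_v)^{-1}$ at the place $v_0$.
\item For $0\ne q\in R$ and $H\ge1$,
$$\sum_{0\ne\xi\in q^{-1}R}H(1+H|\xi|_{v_0})^{-2}\Delta(\xi)\ll\N q.$$
\item Let $m,n\in R$ be non-zero, and $\nu\in R^\times$. With $\xi=mn/q$,
$$\sum_{0\ne q\in R}\frac{|\Kl(m^2,\nu n^2;q)|}{\N q}\,|\xi|_S\,|\xi|_{v_0}^{\eps-1/2}\Delta(\xi)\ll\N(mn)^{1/2+2\eps}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The difference of the two elements satisfies $|\xi-\xi'|_S\ge\N q^{-1}$.

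(2) Group the $\xi$ according to the least integers $j_v\ge0$ with $|\xi|_v\le2^{j_v}$, $v\in S'$. In one group, $\Delta(\xi)\ll\prod2^{-3j_v/2}$. Apply (1) to the group together with $0$, and compare with an integral. This shows that the sum of $H(1+H|\xi|_{v_0})^{-2}$ over the group is $O(\N q\prod2^{j_v})$. The sum over the $j_v$ converges.

(3) We have
\begin{align*}
|\xi|_S|\xi|_{v_0}^{\eps-1/2}\Delta(\xi)&=|\xi|_S^{1/2+\eps}\prod_{v\in S'}\frac{|\xi|_v^{1/2-\eps}}{(1+|\xi|_v)^{3/2}}\\
&\le\Big(\frac{\N(mn)}{\N q}\Big)^{1/2+\eps}\prod_{v\in S'}\min(|\xi|_v,|\xi|_v^{-1})^{1/4}.
\end{align*}
By the unit theorem, the map $u\mapsto(\log|u|_v)_{v\in S'}$ on $R^\times$ has finite kernel, and its image is a lattice. So the sum of the last product over the generators $q$ of an ideal is bounded, uniformly in $m$, $n$ and the ideal. By \eqref{Weil}, it remains to note that
$$\sum_{(q)}\N(\gcd(m^2,q))^{1/2}\,\N q^{-1-\eps/2}\ll\N m^\eps,$$
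which follows from the divisor bound.
\end{proof}

\section{The Kuznetsov formula with character weights}

\subsection{The formula}

Fix a unitary character $\omega$ of $F^\times\backslash\A^\times$, unramified outside $S$. Let $\Pi$ be the set of cuspidal representations of $\GL_2(\A)$ with central character $\omega$ which are unramified outside $S$. For $\pi\in\Pi$, put $L_\pi(s)=L^S(s,\pi,\Ad)$, and define real numbers $a_\pi(n)$ by
\begin{equation}\label{defa}
\sum_{(n)}a_\pi(n)\,\N n^{-s}=L_\pi(s)/\zeta^S(2s).
\end{equation}
Thus $a_\pi(n)$ is the normalized Hecke eigenvalue at $(n)^2$, divided by the value of $\omega$ on $(n)$. We will use three known facts.
\begin{itemize}
\item $L_\pi$ is entire, of polynomial growth in vertical strips, and satisfies $L_\pi(s)=\gamma_\pi(s)L_\pi(1-s)$, where $\gamma_\pi$ is the product over $S$ of the local adjoint gamma factors \cite{GJ}.
\item $L_\pi(1)$ is positive, and its inverse is bounded by a power of the analytic conductor \cite{Brumley}.
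\item At every place, the exponents of $\pi_v$ have real part at most $\frac7{64}$ in absolute value \cite{BB}.
\end{itemize}

For $v\in S$, let $f_v$ be a smooth function on $\GL_2(F_v)$ which transforms by $\omega_v^{-1}$ under the center, and is compactly supported modulo the center. Put $f_S=\bigotimes f_v$. For $\nu\in R^\times$, let $f_{S,\nu}$ be the restriction of $f_S$ to the matrices of determinant $\nu$.

\begin{theorem}\label{thmKuz}
Assume that one of the $f_v$ has trace zero on all principal series representations. Then, for non-zero $m,n\in R$,
\begin{multline*}
C\sum_{\pi\in\Pi}\frac{\tr\pi_S(f_S)}{L_\pi(1)}a_\pi(m)a_\pi(n)\\
=\delta_{(m),(n)}f_S(1)+\frac12\sum_{\nu}\sum_{0\ne q\in R}\frac{\Kl(m^2,\nu n^2;q)}{\N q}\Big|\frac{mn}q\Big|_Sf_{S,\nu}^\sharp\Big(\frac{mn}q\Big).
\end{multline*}
Here $\nu$ runs over representatives of the finite group $R^\times/R^{\times2}$, and $C>0$ depends only on $F$, $S$ and the Haar measure.
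\end{theorem}

\begin{proof}
Complete $f_S$ to a function $f$ on $\GL_2(\A)$, using the units of the spherical Hecke algebras outside $S$. Let $K(g,g')=\sum_{\gamma\in\PGL_2(F)}f(g^{-1}\gamma g')$. Put $u(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$, and $\underline y=\diag(y,1)$ for $y\in F_S^\times$. Let $d_n$ be equal to $\diag(n,n^{-1})$ outside $S$, and to $1$ at $S$. We compute in two ways the integral $\int_{F_S^\times}I(y)\,d^\times y$, where
$$I(y)=\N(mn)\iint_{(F\backslash\A)^2}K\big(u(x_1)d_m\underline y,\,u(x_2)d_n\underline y\big)\psi(x_2-x_1)\,dx_1dx_2.$$

\emph{Spectral side.} Insert the spectral expansion of $K$. The one-dimensional representations do not contribute. Let $\pi$ be either cuspidal, or a representation by Eisenstein series induced from unitary characters $(\chi_1,\chi_2)$. Let $\phi,\phi'\in\pi$ be spherical outside $S$, with Whittaker functions $\mathcal W_\phi,\mathcal W_{\phi'}$. The formula for the spherical Whittaker function gives
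$$\mathcal W_\phi(d_n\underline y)=\N n^{-1}a_\pi(n)\mathcal W_\phi(\underline y).$$
By Rankin--Selberg theory \cite[\S2.2]{MV},
$$\int_{F_S^\times}\mathcal W_\phi(\underline y)\overline{\mathcal W_{\phi'}(\underline y)}\,d^\times y=c_\pi\langle\phi,\phi'\rangle,$$
where $c_\pi=C/L_\pi(1)$ in the cuspidal case, and $c_\pi$ is a constant times $|L^S(1,\chi_1/\chi_2)|^{-2}$ in the Eisenstein case. Summing over an orthonormal basis, we see that $\pi$ contributes $c_\pi a_\pi(m)a_\pi(n)\tr\pi_S(f_S)$. This vanishes for Eisenstein series, by assumption.

To justify the termwise integration in $y$, take a basis adapted to the types of the maximal compact subgroup. By Cauchy--Schwarz, the contribution of $\pi$ with absolute values inside is $O_{m,n}(c_\pi\sum_\phi\|\pi(f)\phi\|)$. The factor $c_\pi$ grows at most polynomially in the Archimedean parameters, while the sum decays faster than any polynomial because $f$ is smooth. So this is integrable over the spectrum.

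\emph{Small Bruhat cell.} The integral over $x_1$ kills all upper triangular classes except the unipotent ones. These contribute
$$\N(mn)\int_\A f(\underline y^{-1}d_m^{-1}u(x)d_n\underline y)\psi(x)\,dx=\delta_{(m),(n)}\,|y|_S\int_{F_S}f_S(u(x))\psi_S(xy)\,dx$$
to $I(y)$. By Fourier inversion, the integral against $d^\times y$ is $\delta_{(m),(n)}f_S(1)$.

\emph{Big Bruhat cell.} A double coset can contribute only if its determinant has even valuation at every place outside $S$. Since $R$ is principal, such cosets are represented, once each, by the matrices $\left(\begin{smallmatrix}&-\nu/c\\c&\end{smallmatrix}\right)$, with $\nu$ as in the statement and $c\in F^\times/\{\pm1\}$. After unfolding, and changing the sign of $x_1$, such a coset contributes
$$\N(mn)\iint_{\A^2}f\left(\underline y^{-1}d_m^{-1}\begin{pmatrix}cx_1&cx_1x_2-\nu/c\\c&cx_2\end{pmatrix}d_n\underline y\right)\psi(x_1+x_2)\,dx_1dx_2.$$
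Put $q=cmn$ and $\xi=1/c=mn/q$. Outside $S$, the argument of $f$ has determinant $\nu$, lower left entry $q$, and diagonal entries $\alpha=qx_1/m^2$, $\beta=qx_2/n^2$. It lies in the support exactly when $q,\alpha,\beta$ are integral and $\alpha\beta\equiv\nu$ modulo $q$. So the integral outside $S$ vanishes unless $q\in R$, and then it equals $\N(mn)^{-2}\Kl(m^2,\nu n^2;q)$. The integral at $S$ is $|\xi|_S^2J_{f_{S,\nu}}(cy,\xi)$, whose integral against $d^\times y$ is $|\xi|_S^2f_{S,\nu}^\sharp(\xi)$. As $|\xi|_S=\N(mn)/\N q$, we obtain the stated term.

By the second bound of Lemma \ref{lemdecay} and by Lemma \ref{lemlattice}(3), the sum over $q$ and the integral over $y$ converge absolutely together, so they may be interchanged.
\end{proof}

\subsection{Passage to the quaternion algebra}\label{ssquat}

For $v\in S'$, fix a compact subgroup $K_v\subset B_v^\times$, which is open if $v$ is finite, and equal to $B^1(F_v)$ if $v$ is real. Put $K=\prod_{v\in S'}K_v$. Assume that $\omega_v$ is trivial on $K_v\cap F_v^\times$, and that $\omega_{v_0}(-1)=1$. Fix $f'=\bigotimes_{v\in S'}f'_v$, where $f'_v$ is a $K_v$-biinvariant function on $B_v^\times$ which transforms by $\omega_v^{-1}$ under the center, and is compactly supported modulo the center. At $v_0$ we use
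$$f_k(g)=\omega_{v_0}(|\det g|^{1/2})^{-1}\varphi_k(g).$$

Let $\mathcal A$ be the set of infinite-dimensional automorphic representations $\sigma$ of $B^\times(\A)$ with central character $\omega$, unramified outside $S$, which have non-zero vectors fixed by $\SO(2)\times K$. For $\sigma\in\mathcal A$, the component $\sigma_{v_0}$ is a twist of the representation induced from $(|\cdot|^{ir_\sigma},|\cdot|^{-ir_\sigma})$. With the usual Haar measure, $\tr\sigma_{v_0}(f_k)=h(r_\sigma)$. The numbers $r_\sigma$ are real, apart from finitely many in $i[-\frac7{64},\frac7{64}]$. We define $L_\sigma$, $\gamma_\sigma$ and $a_\sigma$ through the Jacquet--Langlands correspondence.

\begin{corollary}\label{corKuz}
Uniformly in $k$, $m$ and $n$,
$$\sum_{\sigma\in\mathcal A}\frac{\tr\sigma_{S'}(f')}{L_\sigma(1)}h(r_\sigma)a_\sigma(m)a_\sigma(n)\ll\delta_{(m),(n)}|k(0)|+\|k\|_\eps\,\N(mn)^{1/2+2\eps}.$$
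\end{corollary}

\begin{proof}
Take $f_{v_0}=f_k$, and $f_v=f'_v$ at the places of $S'$ where $B$ splits. Let $v$ be a place where $B$ ramifies; there is at least one. Only finitely many irreducible representations $\sigma_v$ with central character $\omega_v$ have $\tr\sigma_v(f'_v)\ne0$. Let $f_v$ be the linear combination, with these traces as coefficients, of pseudo-coefficients of the corresponding discrete series of $\GL_2(F_v)$ \cite{CD,Kazhdan}. A pseudo-coefficient has trace $1$ on its own discrete series, and trace $0$ on all other discrete series and on all principal series.

Thus Theorem \ref{thmKuz} applies. A local component of a cuspidal representation is a discrete series or a principal series, so by the global correspondence \cite{JL} the left hand side of the theorem is $C$ times our sum. On the right hand side, $f_S(1)\ll|k(0)|$, and Lemma \ref{lemdecay} gives
$$f_{S,\nu}^\sharp(\xi)\ll\|k\|_\eps|\xi|_{v_0}^{\eps-1/2}\Delta(\xi).$$
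We conclude by Lemma \ref{lemlattice}(3).
\end{proof}

\subsection{Adjoint $L$-functions}

Put $w_\sigma=\dim(\sigma_{S'}^K)/L_\sigma(1)>0$.

\begin{proposition}\label{propmoment}
There is a constant $A=A(\eps)$ such that, for $T\ge1$ and $\Re s=\frac12$,
$$\sum_{|r_\sigma|\le T}w_\sigma|L_\sigma(s)|\ll T^{2+\eps}|s|^A.$$
\end{proposition}

\begin{proof}
Apply Corollary \ref{corKuz} to the projector onto $K$-invariants, with $k$ as in Lemma \ref{lemtest}(2). By positivity, for any complex numbers $b_n$,
\begin{equation}\label{spectralsieve}
\sum_{|r_\sigma|\le T}w_\sigma\Big|\sum_{(n):\,\N n\le M}b_na_\sigma(n)\Big|^2\ll(T^2+M^{2+\eps})\sum|b_n|^2.
\end{equation}
In particular, $\sum_{|r_\sigma|\le T}w_\sigma\ll T^2$. By Cauchy--Schwarz, it suffices to prove the stated bound with $|L_\sigma(s)|^2$ in place of $|L_\sigma(s)|$.

By the bound $\frac7{64}$, the function $\gamma_\sigma(z)$ is holomorphic for $\Re z\le\frac12$. Consider a fixed vertical strip in this half-plane. The factors at $S'$ are bounded there by a power of $1+|z|$, since the local conductors are bounded. The factor at $v_0$ is the product of $\Gamma_\RR(1-z-\mu)/\Gamma_\RR(z+\mu)$ over $\mu=0,\pm2ir_\sigma$. By Stirling's formula,
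$$\gamma_\sigma(z)\ll T^{1-2\Re z}(1+|z|)^A\qquad(|r_\sigma|\le T),$$
where $A$ depends on the strip. The functional equation gives
$$L_\sigma(s)=\frac1{2\pi i}\int_{(2)}\Big(T^uL_\sigma(s+u)+T^{-u}\gamma_\sigma(s-u)L_\sigma(1-s+u)\Big)e^{u^2}\frac{du}u.$$
Both $T^u$ and $T^{-u}\gamma_\sigma(s-u)$ are $O(T^{\Re u}(|s|+|u|)^A)$.

Expand the two Dirichlet series, and put $M=T^{1+\eps}$. For the terms of norm greater than $M$, we move the contour to $\Re u=1+1/\eps$; they contribute $O(|s|^A)$. For the others, we move it to $\Re u=\eps$. By \eqref{defa}, the truncated series at a point $z$ with $\Re z=\frac12+\eps$ equals $\sum_{\N n\le M}b_na_\sigma(n)$, where
$$b_n=\N n^{-z}\sum_{(l):\,\N(l^2n)\le M}\N l^{-2z}\ll\N n^{-1/2-\eps}.$$
These coefficients do not depend on $\sigma$. Cauchy--Schwarz in $u$ and \eqref{spectralsieve} finish the proof.
\end{proof}

\subsection{Removing the harmonic weights}

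\begin{theorem}\label{thmspectral}
Let $W$ be a $(Z,H)$-window, and let $h$ be the transform of $k_W$. Then
$$\sum_{\sigma\in\mathcal A}\tr\sigma_{S'}(f')\,h(r_\sigma)\ll Z^{1/2+\eps}H^{-1/4}.$$
\end{theorem}

\begin{proof}
Put $T=Z/H$. For any $Y>0$, Mellin inversion and \eqref{defa} give
\begin{equation}\label{unweight}
\sum_{(n)}\frac{a_\sigma(n)}{\N n}e^{-\N n/Y}=\frac{L_\sigma(1)}{\zeta^S(2)}+E_\sigma,
\end{equation}
where
$$E_\sigma=\frac1{2\pi i}\int_{(1/2)}\frac{L_\sigma(s)}{\zeta^S(2s)}\Gamma(s-1)Y^{s-1}ds.$$
Here we used that $1/\zeta^S(2s)$ is holomorphic and of polynomial growth for $\Re s\ge\frac12$. Multiply \eqref{unweight} by $\tr\sigma_{S'}(f')h(r_\sigma)/L_\sigma(1)$, which is $O(w_\sigma|h(r_\sigma)|)$, and sum over $\sigma$. The first term on the right produces the sum to be estimated, divided by $\zeta^S(2)$.

By Corollary \ref{corKuz} with $m=1$, and Lemma \ref{lemtest}(1), the left hand side contributes
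$$\ll H^{1/2+\eps}\sum_{(n)}\N n^{-1/2+2\eps}e^{-\N n/Y}\ll H^{1/2+\eps}Y^{1/2+2\eps}.$$
By Proposition \ref{propmoment}, the terms $E_\sigma$ with $r_\sigma$ real contribute
$$\ll Y^{-1/2}\sum_{j\ge0}T^{-1}2^{-4j}(2^jT)^{2+\eps}\ll T^{1+\eps}Y^{-1/2}.$$
For each of the finitely many other $\sigma$ we have $E_\sigma\ll1$: this follows from the integral if $Y\ge1$, and from \eqref{unweight} if $Y\le1$. So they contribute $O(Z^{7/32})$.

We choose $Y=TH^{-1/2}$. Then $(HY)^{1/2}$ and $TY^{-1/2}$ are both equal to $Z^{1/2}H^{-1/4}$, which is at least $Z^{1/4}>Z^{7/32}$.
\end{proof}

\section{Sums over traces}\label{sectraces}

\subsection{The mass formula}

Fix a totally positive $\nu\in R^\times$, and a function $\varphi\in C_c^\infty(B^\nu(F_{S'}))$. We assume that $\varphi(-g)=\varphi(g)$, and that $\varphi$ is constant in the Archimedean variables, which range over compact sets. Thus $\varphi$ is a finite sum of pure tensors. For $t\in F$, let $\tau_t$ be the value of $t/\sqrt\nu$ at $v_0$.

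For $t\in R$, let $\rho_q(t)$ be the number of roots of $x^2-tx+\nu$ modulo $q$. As in \cite{Zagier}, put
$$L(s,t)=\frac{\zeta^S(2s)}{\zeta^S(s)}\sum_{(q)}\frac{\rho_q(t)}{\N q^s}=\sum_{(q)}\frac{\lambda_q(t)}{\N q^s}.$$
Suppose that $t^2-4\nu=dl^2\ne0$, with $d,l\in R$ and $d$ squarefree. Let $\chi_d$ be the quadratic residue symbol of $d$, a character on the ideals of $R$. Let $\varpi$ be a prime of $R$ of norm $p$, and let $j$ be the valuation of $dl^2$ at $\varpi$. Then $\rho_{\varpi^i}(t)=p^{\lfloor i/2\rfloor}$ for $i\le j$. For $i>j$, it equals $p^{j/2}(1+\chi_d(\varpi))$ if $j$ is even, and $0$ if $j$ is odd. Multiplying the Euler factors, we get
\begin{equation}\label{Zagier}
L(s,t)=L^S(s,\chi_d)\sum_{(b)\mid l^2}\frac{c_t(b)}{\N b^s},\qquad|c_t(b)|\le\N b^{1/2}.
\end{equation}
Explicitly, $c_t(b_1b_2^2)=\mu(b_1)\chi_d(b_1)\N b_2$ if $b_1$ is squarefree and $b_1b_2\mid l$, and the other coefficients vanish.

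For $t\in R$ with $t^2\ne4\nu$, we define
$$A(t)=\varphi^\flat(t)L(1,t).$$
If $t^2-4\nu$ is a square, there are no elements of trace $t$ and norm $\nu$ at a ramified place. In that case $\varphi^\flat(t)=0$, and we understand that $A(t)=0$.

Let $\varphi_\A=\varphi_k\otimes\varphi\otimes\bigotimes_{v\notin S}1_{\mathcal O_v}$, a function on $B^\nu(\A)$, and put
$$\Theta_t(g)=\sum_{\gamma\in B^\nu(F),\ \tr\gamma=t}\varphi_\A(g^{-1}\gamma g),\qquad g\in[G].$$
This vanishes unless $t\in R$. The following is a case of Siegel's mass formula.

\begin{lemma}\label{lemmass}
For $t\in R$ with $t^2\ne4\nu$, the mean value of $\Theta_t$ on $[G]$ is $c\,\varphi_k^\flat(\tau_t)A(t)$, where $c>0$ does not depend on $k$ or $t$.
\end{lemma}

\begin{proof}
Let $E=F[x]/(x^2-tx+\nu)$. If $E$ does not embed in $B$, then it fails to embed at some ramified place, and both sides vanish.

Otherwise, let $X_t\subset B^\nu$ be the variety of elements of trace $t$. By the Skolem--Noether theorem, its rational points form one $G(F)$-orbit, and its adelic points form one $G(\A)$-orbit. The stabilizer is the torus $E^\times/F^\times$. Both this torus and $G$ have Tamagawa number $2$ \cite{Weil}. So the mean value unfolds to the integral of $\varphi_\A$ against the quotient of their Tamagawa measures. Up to a constant independent of $t$, this quotient is $L^S(1,\chi_d)$ times the product of the local measures $dg/dt$, with convergence factors $L_v(1,\chi_d)^{-1}$ for $v\notin S$.

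At $S$, the local integrals are the trace densities. At a place $v\notin S$ of norm $p$, the formula $dg=dx\,dz\,d^\times c$ shows that the local integral is
$$(1-p^{-1})\sum_{i\ge0}\rho_{\varpi^i}(t)p^{-i}=(1-p^{-2})L_v(1,t).$$
Taking the product gives the claim.
\end{proof}

Let $\mathcal T$ be the set of $t\in R$ with $\tau_t>2$ and $\varphi^\flat(t)\ne0$. For $t\in\mathcal T$, the number $t^2-4\nu$ is not a square, and $\N(t^2-4\nu)\ll\tau_t^2$. By \eqref{Zagier} and the convexity bound, $A(t)\ll\tau_t^\eps$.

\begin{lemma}\label{lemtraces}
The number of $t\in\mathcal T$ with $\tau_t$ in a given interval of length $H\ge1$ is $O(H)$. The number of $t\in\mathcal T$ with $\tau_t\le Z$ and $F(\sqrt{t^2-4\nu})=E$ is $O(\log Z)$, uniformly in the field $E$.
\end{lemma}

\begin{proof}
The set $\mathcal T$ is bounded at the places of $S'$, so the first claim follows from Lemma \ref{lemlattice}(1).

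For the second, choose a root $\gamma\in E$ of $x^2-tx+\nu$; it determines $t$. It is a unit outside $S$, and its absolute values over $S'$ are bounded above and below. Its two absolute values over $v_0$ have a fixed product, and their logarithms are $O(\log Z)$. Divide the $\gamma$ into $O(\log Z)$ classes, according to the integer part of one of these logarithms. Quotients of elements of one class have bounded height and bounded degree. By Northcott's theorem, they lie in a finite set independent of $E$.
\end{proof}

\subsection{Quadratic $L$-functions}

Let $d$ run over the non-square squarefree elements of $R$, modulo squares of units. The quadratic large sieve of Heath-Brown \cite{HB}, extended to number fields by Goldmakher and Louvel \cite[Theorem 1.1]{GL}, states that
\begin{equation}\label{quadsieve}
\sum_{\N d\le D}\Big|\sum_{(n):\,\N n\le M}b_n\chi_d(n)\Big|^2\ll(DM)^\eps(D+M)\sum|b_n|^2
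\end{equation}
when $b_n$ is supported on squarefree ideals. (Their theorem is stated in the dual form, for the family of characters indexed by ideals which is described in \cite[\S2]{GL}. Our $\chi_d$ differs from the member indexed by $(d)$ by one of the finitely many $\chi_u$, $u\in R^\times/R^{\times2}$, and this factor can be absorbed in $b_n$.)

Put $L_V(t)=\sum_{(q)}\lambda_q(t)\N q^{-1}e^{-\N q/V}$. Over $\Q$, the next lemma and its proof are due to Kaneko \cite[\S3]{Kaneko}.

\begin{lemma}\label{lemtail}
Fix an integer $j\ge2$. For $Z\ge4$ and $V=Z^{2/j}$,
$$\sum_{t\in\mathcal T,\ \tau_t\le2Z}|L(1,t)-L_V(t)|^{2j}\ll Z^\eps.$$
\end{lemma}

\begin{proof}
Put $E_d(Y)=L^S(1,\chi_d)-\sum_{(n)}\chi_d(n)\N n^{-1}e^{-\N n/Y}$. We claim that
\begin{equation}\label{Ed}
\sum_{\N d\le D}|E_d(Y)|^{2j}\ll Z^\eps(1+DY^{-j})\qquad(D\ll Z^2,\ 0<Y\le Z).
\end{equation}
Let $Y_1=Z^8$. Mellin inversion and the convexity bound on the critical line give $E_d(Y_1)\ll(\N d/Y_1)^{1/2}$, which is negligible. The difference $E_d(Y)-E_d(Y_1)$ is a sum of the $\chi_d(n)$, with coefficients independent of $d$ and bounded by $1/\max(\N n,Y)$. The terms with $\N n>Y_1^2$ are negligible too. We split the others into $O(\log Z)$ ranges $M\le\N n<2M$.

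The $j$-th power of the sum over one range has length $O(M^j)$, and coefficients $O(Z^\eps\max(M,Y)^{-j})$. Write its indices as $n_1n_2^2$ with $n_1$ squarefree. Apply Minkowski's inequality to the sum over $n_2$, and \eqref{quadsieve} to the sum over $n_1$; the sum over $n_2$ costs only a logarithm. We find that the $2j$-th moment of the range is
$$\ll Z^\eps(D+M^j)M^j\max(M,Y)^{-2j}\le Z^\eps(DY^{-j}+1).$$
This proves \eqref{Ed}.

By \eqref{Zagier}, $L(1,t)-L_V(t)=\sum_{(b)\mid l^2}c_t(b)\N b^{-1}E_d(V/\N b)$. This sum has $O(Z^\eps)$ terms, and $\N d\ll Z^2/\N b$ in each of them. By Lemma \ref{lemtraces}, each $d$ arises from $O(\log Z)$ traces. Hence the sum in the statement is
$$\ll Z^\eps\sum_{(b):\,\N b\ll Z^2}\N b^{-j}\Big(1+\frac{Z^2}{\N b}\cdot\frac{\N b^j}{V^j}\Big).$$
Since $V^j=Z^2$, this is $O(Z^\eps)$.
\end{proof}

\subsection{Short windows}

For a $(Z,H)$-window $W$, put
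$$\Sigma(W)=\sum_{t\in\mathcal T}W(\tau_t)A(t).$$
Let $\kappa=|\nu|_{v_0}^{1/2}\varphi^\sharp(0)$. For $\frac12\le\theta<1$, we denote by $\mathrm H(\theta)$ the hypothesis that no $L$-function of a non-trivial quadratic Hecke character of $F$ vanishes in $\Re s>\theta$.

\begin{proposition}\label{propshort}
For every fixed integer $j\ge2$,
$$\Sigma(W)=\kappa\int W+O\big(Z^\eps(H^{1-\frac1{2j}}+Z^{\frac1j})\big).$$
Under $\mathrm H(\theta)$, the error is $O(Z^\eps H^{1/(3-2\theta)})$.
\end{proposition}

\begin{proof}
The function $\Phi(t)=W(\tau_t)\varphi^\flat(t)$ makes sense on $F_S$. By Lemma \ref{lemdecay}, it is continuous and compactly supported, and
$$\widehat\Phi(\xi)\ll H(1+H|\xi|_{v_0})^{-2}\Delta(\xi),\qquad\widehat\Phi(0)=\kappa\int W.$$
A root $x$ of $x^2-tx+\nu$ modulo $q$ is invertible, and $t\equiv x+\nu x^{-1}$. So Poisson summation gives
$$\sum_{t\in R}\Phi(t)\rho_q(t)=\frac1{\N q}\sum_{m\in R}\Kl(m,\nu m;q)\,\widehat\Phi(m/q).$$
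It is valid because $\Phi$ is continuous and $\sum_m|\widehat\Phi(m/q)|$ converges. By \eqref{Weil} and Lemma \ref{lemlattice}(2), the terms with $m\ne0$ contribute
$$\ll\N q^{-1/2+\eps}\sum_{(b)\mid q}\N b^{1/2}\sum_{0\ne\xi\in(b/q)R}|\widehat\Phi(\xi)|\ll\N q^{1/2+\eps}.$$
The term $m=0$ is $\widehat\Phi(0)$ times the $q$-th coefficient of $\zeta^S(s)/\zeta^S(s+1)$. The coefficients of $\zeta^S(2s)/\zeta^S(s)$ are $\pm1$, so we deduce that
$$\sum_{t\in R}\Phi(t)\lambda_q(t)=\widehat\Phi(0)\lambda_q^0+O(\N q^{1/2+\eps}),\qquad\sum_{(q)}\frac{\lambda^0_q}{\N q^s}=\frac{\zeta^S(2s)}{\zeta^S(s+1)}.$$
The last series converges absolutely for $\Re s>\frac12$, and equals $1$ at $s=1$. Hence, for $V\ge1$,
\begin{equation}\label{truncated}
\sum_{t\in R}\Phi(t)L_V(t)=\kappa\int W+O\big(HV^{-1/2+\eps}+V^{1/2+\eps}\big).
\end{equation}

Take $V=Z^{2/j}$, so that $HV^{-1/2}\le H^{1-1/j}$. The function $\Phi$ is bounded, and the $t\in R$ where it does not vanish are $O(H)$ elements of $\mathcal T$. By H\"older's inequality and Lemma \ref{lemtail}, replacing $L_V(t)$ by $L(1,t)$ costs $O(Z^\eps H^{1-\frac1{2j}})$. This proves the first claim.

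Under $\mathrm H(\theta)$, Littlewood's argument (the Borel--Carath\'eodory and three circles theorems) gives $L^S(s,\chi_d)\ll(\N d\,|s|)^\eps$ for $\Re s\ge\theta+\eps$. By \eqref{Zagier} and Mellin inversion, $L(1,t)-L_V(t)\ll Z^\eps V^{\theta-1+\eps}$. We now take $V=H^{2/(3-2\theta)}$ in \eqref{truncated}.
\end{proof}

\subsection{Long windows}

\begin{proposition}\label{proplong}
We have $\Sigma(W)=\kappa\int W+O(Z^{1/2+\eps}H^{-1/4})$.
\end{proposition}

\begin{proof}
We realize $\Sigma(W)$ in the trace formula for $B^\times$. By linearity, we may assume that $\varphi=\bigotimes_{v\in S'}\varphi_v$, with $\varphi_v$ constant for real $v$, and $\varphi_v(-g)=s_v\varphi_v(g)$ for signs $s_v$ of product $1$. Put $\varphi_{v_0}=\varphi_k$ with $k=k_W$, and $s_{v_0}=1$.

The signs define a character of the finite subgroup $\{\pm1\}^S/\{\pm1\}$ of
$$F_S^\times/R^\times=\A^\times\Big/F^\times\prod_{v\notin S}\mathfrak o_v^\times.$$
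Fix an extension to a unitary character $\omega$ of the whole group. For $v\in S$, define $f_v$ on $B_v^\times$ by
$$f_v(zg)=\omega_v(z)^{-1}\varphi_v(g)\qquad(z\in F_v^\times,\ g\in B^\nu(F_v)),$$
and by zero off this open and closed set. Then $f_{v_0}$ is a fixed multiple of $f_k$, and $f'=\bigotimes_{v\in S'}f_v$ is as in \S\ref{ssquat}, for suitable $K$. Outside $S$ we take the units of the spherical Hecke algebras, and we put $f=\bigotimes f_v$.

Suppose that $f(g^{-1}\gamma g)\ne0$, with $\gamma\in B^\times(F)$. Then $\nr\gamma$ has even valuation outside $S$, so after scaling $\gamma$ we have $\nr\gamma=\nu u$ with $u\in R^\times$. Moreover, $u$ is a square at all places of $S$. So $F(\sqrt u)/F$ is unramified, and split at $S$. Since $R$ is principal, class field theory shows that this extension is trivial. Thus we can scale $\gamma$ to have norm $\nu$, in exactly two ways, and
$$\sum_{\gamma\in G(F)}f(g^{-1}\gamma g)=\frac12\sum_{t\in R}\Theta_t(g).$$

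Integrate over the compact space $[G]$. On the right, the terms with $t^2=4\nu$ involve only central elements, and contribute $O(|k(0)|)=O(1)$. By Lemmas \ref{lemmass} and \ref{lemtest}(1), the finitely many non-zero terms with $|\tau_t|<2$ also contribute $O(1)$. Since $A(-t)=A(t)$, the remaining terms give a fixed positive multiple of $\Sigma(W)$.

On the left we obtain $\sum\tr\sigma(f)$, the sum being over the automorphic representations with central character $\omega$, each of which has multiplicity one. Finitely many one-dimensional representations contribute, each a fixed multiple of $h(i/2)=2\int W+O(1)$. The others are estimated by Theorem \ref{thmspectral}.

This proves the proposition with some constant $\kappa'$ in place of $\kappa$. Now take $W(\tau)=W_1(\tau/Z)$, with $W_1$ fixed and of non-zero integral, and let $Z\to\infty$. Proposition \ref{propshort} shows that $\kappa'=\kappa$.
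\end{proof}

\section{The prime geodesic theorem}

\subsection{Multiplicities of lengths}

Let $\Gamma\subset G(F)$ be a lattice in $\PSL_2(\RR)$ containing the image of $\Gamma_U$. The norm maps $\Gamma$ onto a finite subgroup of $F^\times/F^{\times2}$. Let $\nu$ run over representatives of this subgroup; they are totally positive. Let $\Gamma_\nu$ be the set of elements of $B^\nu(F)$ with image in $\Gamma$. It is a finite union of cosets of $\Gamma_U$, and is stable under conjugation by $\Gamma$.

By strong approximation, the closure of $\Gamma_\nu$ in $B^\nu(\A_f)$ is the compact open set $\Omega_\nu=\Gamma_\nu U$. This set is stable under multiplication by $-1$ and under conjugation by $U$, and $\Omega_\nu\cap B^\nu(F)=\Gamma_\nu$. We choose $S$ so large that each $\nu$ lies in $R^\times$, and the characteristic function of each $\Omega_\nu$ has the form $\varphi_\nu\otimes\bigotimes_{v\notin S}1_{\mathcal O_v}$. We regard $\varphi_\nu$ as a function on $B^\nu(F_{S'})$, constant in the Archimedean variables. Section \ref{sectraces} applies to $(\nu,\varphi_\nu)$, and we mark the objects defined there with an index $\nu$.

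A hyperbolic element $P\in\Gamma$ has a unique lift to $\bigcup\Gamma_\nu$ whose trace $t$ satisfies $\tau_t>2$, and then $\tau_t=NP^{1/2}+NP^{-1/2}$. Let $\ell_\nu(t)$ be the sum of $\log NP_0$ over the conjugacy classes with given $\nu$ and $t$. The next lemma uses the stabilization argument of Labesse and Langlands \cite{LL}.

\begin{lemma}\label{lemmult}
There are constants $c_\nu>0$ such that, for $t\in R$ with $\tau_t>2$,
$$\ell_\nu(t)=c_\nu\,e_\nu(t)\sqrt{\tau_t^2-4}\,A_\nu(t),\qquad0\le e_\nu(t)\le2.$$
Moreover, $e_\nu(t)=1$ unless $F(\sqrt{t^2-4\nu})$ belongs to a fixed finite set of fields.
\end{lemma}

\begin{proof}
Choose $k\ge0$ with $Q(\tau_t^2-4)>0$. By strong approximation, the mean value of $\Theta_t$ on $[B^1]$ equals the mean value on $\Gamma_U\backslash\HH$ of the $\Gamma$-invariant function
$$z\mapsto\sum_{\gamma\in\Gamma_\nu,\ \tr\gamma=t}k(z,\gamma z).$$
By the usual evaluation of the hyperbolic terms in the Selberg trace formula \cite{Hejhal}, this mean value is
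$$\frac{\ell_\nu(t)}{\operatorname{vol}(\Gamma\backslash\HH)}\cdot\frac{Q(\tau_t^2-4)}{\sqrt{\tau_t^2-4}}.$$

Let $K_f\subset B^\times(\A_f)$ be a compact open subgroup normalizing $\Omega_\nu$. The function $g\mapsto\int_{[B^1]}\Theta_t(g_1g)\,dg_1$ factors, via the norm, through the finite group $\A^\times/F^\times\A^{\times2}\nr(K_f)$. With probability measures, Fourier inversion on this group gives
$$\int_{[B^1]}\Theta_t=\sum_\eta\int_{[G]}\Theta_t(g)\,\eta(\nr g)\,dg,$$
where $\eta$ runs over its characters. By Lemma \ref{lemmass}, the term $\eta=1$ equals $\pi c\,Q(\tau_t^2-4)A_\nu(t)$.

We may assume that $\Theta_t\ne0$. Let $E=F(\sqrt{t^2-4\nu})$. After unfolding, the term indexed by $\eta$ contains the integral of $\eta\circ\N_{E/F}$ over $\A_E^\times/E^\times\A^\times$. For $\eta\ne1$, this vanishes unless $\eta$ is the quadratic character attached to $E$, which can happen for only finitely many $E$. In that case, the term is at most the term $\eta=1$ in absolute value, because $\Theta_t\ge0$.
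\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thmmain}
Let $\Gamma$ be a cocompact congruence Fuchsian group, arising from the totally real field $F$. Let $x\ge2$.
\begin{enumerate}
\item We have $\Psi_\Gamma(x)=x+O(x^{9/13+\eps})$.
\item For every fixed integer $j\ge2$, and $x^{1/2}\le y\le x$,
$$\Psi_\Gamma(x+y)-\Psi_\Gamma(x)=y+O\Big(x^\eps\,y\,(x^{1/2}/y)^{\frac1{2j}}+x^{\frac12+\frac1{2j}+\eps}\Big).$$
\item If $\mathrm H(\theta)$ holds for $F$, then $\Psi_\Gamma(x)=x+O\big(x^{\frac12+\frac1{7-2\theta}+\eps}\big)$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item For $y\ge x^{1/2+\delta}$ and $j\ge1/\delta$, Statement (2) is an asymptotic formula with a power saving. This gives the second assertion of the Main Theorem, which for the modular group is due to Bykovski\u\i\ \cite{Bykovskii}. The exponent $\frac12$ cannot be lowered: by Lemma \ref{lemtraces}, there are only $O(x^{1/2})$ distinct norms up to $x$.
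\item For $F=\Q$, Statement (3) appears in \cite[Appendix]{AR2}; see also \cite{Kaneko}. It improves on (1) when $\theta<\frac9{10}$. The hypothesis $\mathrm H(\frac78)$ has been announced in \cite{OpenAI} for $\Q$, and in \cite{Liu} for all number fields. It gives the exponent $\frac{29}{42}$ for all $\Gamma$ as above. Statements (1) and (2) do not depend on these preprints.
\end{enumerate}
\end{remarks}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may assume that $x\ge16$. Put $X=x^{1/2}$. Then $\Psi_\Gamma(x)$ is the sum of $\ell_\nu(t)$ over all $\nu$, and all $t\in R$ with $2<\tau_t\le X+X^{-1}$. By Lemmas \ref{lemmult} and \ref{lemtraces}, each term is $O(X^{1+\eps})$, and $e_\nu(t)\ne1$ for only $O(\log X)$ elements of $\mathcal T_\nu$ in this range. Therefore
\begin{equation}\label{Psi}
\Psi_\Gamma(x)=\sum_\nu c_\nu\sum_{t\in\mathcal T_\nu,\ 4\le\tau_t\le X}\tau_tA_\nu(t)+O(X^{1+\eps}).
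\end{equation}

Consider an interval $[X_1,X_2]$ with $X_1\ge4$. Take a smooth partition of unity on its interior, in which the length of each piece is comparable to its distance from the nearer endpoint, and does not exceed that distance. Discard the pieces of length less than $1$. This writes the characteristic function of the interval as a sum of $O(\log X_2)$ windows, plus a bounded function supported within $O(1)$ of the endpoints. The windows have $Z\le X_2$ and $H\le X_2-X_1$. If $W$ is a $(Z,H)$-window, then so is $\tau W(\tau)/Z$. It follows that
\begin{equation}\label{partition}
\sum_{t\in\mathcal T_\nu,\ X_1\le\tau_t\le X_2}\tau_tA_\nu(t)=\frac{\kappa_\nu}2(X_2^2-X_1^2)+O\big(X_2^{1+\eps}(1+\mathcal E)\big),
\end{equation}
where $\mathcal E$ is any upper bound for $|\Sigma_\nu(W)-\kappa_\nu\int W|$ on such windows.

For $H\le Z^{6/13}$, we use Proposition \ref{propshort} with $j=3$. For $H\ge Z^{6/13}$, we use Proposition \ref{proplong}. In both cases the error is $O(Z^{5/13+\eps})$. So \eqref{Psi} and \eqref{partition} give
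$$\Psi_\Gamma(x)=C_\Gamma x+O(X^{18/13+\eps}),\qquad C_\Gamma=\frac12\sum_\nu c_\nu\kappa_\nu.$$
Comparison with \eqref{classical} shows that $C_\Gamma=1$. This proves (1).

For (2), apply \eqref{partition} with $X_1=x^{1/2}$ and $X_2=(x+y)^{1/2}$. All the windows have $H\le y/X$, so Proposition \ref{propshort} allows us to take
$$\mathcal E\ll X^\eps\big((y/X)^{1-\frac1{2j}}+X^{\frac1j}\big).$$

For (3), we argue as for (1), using the conditional part of Proposition \ref{propshort} and the inequality $\min(H^{1/(3-2\theta)},Z^{1/2}H^{-1/4})\le Z^{2/(7-2\theta)}$.
\end{proof}

\end{document}
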